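\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Sy{{\cal S}}
\def\eps{\varepsilon}
\def\pf{{\sl Proof of Proposition.} }
\def\endpf{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large \bf Integrable geodesic flows with positive Liouville entropy
on all closed surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction and main results}

We prove the following theorem.

\begin{theorem}
Let $M$ be any closed connected surface, orientable or not, and let
$0<c_0<1$. Then $M$ carries a $C^\infty$ Riemannian metric such that

i) its geodesic flow is Liouville integrable by $C^\infty$ first
integrals, which are independent on a dense open set;

ii) this set has normalized Liouville measure greater than $c_0$;

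iii) the entropy of the flow with respect to the Liouville measure is
positive;

iv) the topological entropy of the flow is positive.
\end{theorem}

We first fix the terminology and describe what was known. We use the
definition of Bolsinov and Taimanov \cite{BT}: the geodesic flow of an
$n$-manifold is (Liouville) integrable if it has $n$ first integrals in
involution which are functionally independent on a dense open set. On a
surface this means that there is an invariant function $I$ on the unit
bundle $SM$ with $dI\ne0$ on a dense open set.

Kozlov \cite{K} showed that analytic integrability is impossible on
oriented surfaces of genus greater than one, and Taimanov \cite{T}
found obstructions in all dimensions. Paternain \cite{P} proved that
the topological entropy of an integrable flow vanishes under conditions
on the singular set. For analytic metrics and integrals such conditions
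were recently removed by Chen and Jiang \cite{CJ} and by Liu, Liu and
Zhang \cite{LLZ}.

The smooth case is different. Developing an example of Butler
\cite{B1}, Bolsinov and Taimanov \cite{BT} found an integrable geodesic
flow with positive topological entropy on a three-dimensional torus
bundle. Further examples on torus bundles were given in \cite{BT2,B2}.
All of them have dimension at least three, an infinite solvable
fundamental group, and zero Liouville entropy. Theorem 1 lowers the
dimension to the least possible one, removes every restriction on the
topology in this dimension, and replaces topological entropy by
Liouville entropy. In particular, there is a simply connected example,
and Kozlov's theorem fails in the $C^\infty$ category.

The limits of the result are as follows. Our metrics, unlike that of
\cite{BT}, are not analytic. In dimensions above two we obtain only
products (Corollary 2). Finally, independence of the integrals is
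sometimes required on a set of full measure, as in \cite{BT2}. This is
incompatible with iii), and we do not know whether a surface of higher
genus admits an integrable flow in that stronger sense. Thus Problem 1
and Conjecture 1 of \cite{BT2} (the smooth version of Kozlov's theorem
and the bound $b_k(M^n)\le b_k(T^n)$) are settled here in the negative
for the definition of \cite{BT} only.

The proof starts from a hyperbolic surface whose cusps are closed by
caps of revolution, as in the work of Donnay \cite{D}. Geodesics which
barely enter a cap are very sensitive to its shape. We use this to
create, by a $C^\infty$-small change, a parabolic closed geodesic
through any open set where the flow is still hyperbolic, keeping
hyperbolicity elsewhere. This geodesic is then opened into an integrable
island by a bifurcation of the type studied by Przytycki \cite{Pr} and
Liverani \cite{Li}. After infinitely many steps the islands are dense.

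To make the islands exactly integrable we realize a small symplectic
map by a conformal change of a round sphere (Proposition 7). The use of
the Funk transform and the Nash--Moser theorem goes back to Guillemin
\cite{G}, and our argument follows the scheme of Ambrozio, Marques and
Neves \cite{AMN}. Closely related realization theorems are proved in
\cite{LLUZ,CY,Ri}. We include a proof of the variant that we need.

\section{The metric on $M$ and its geodesic flow}

Take the barycentric subdivision of a simplicial triangulation of $M$.
Denote by $2$ the barycenter of an original triangle, by $1$ and $3$
two vertices of that triangle, and by $0$ any other vertex. Then $2$
has degree six, the edges $21$ and $23$ are two steps apart at $2$, and
$1$ is not adjacent to $3$.

Replace all triangles by ideal hyperbolic triangles glued without
shear. The universal cover becomes the half-plane $y>0$ with the Farey
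tessellation. A vertex $j$ of degree $d_j$ becomes a cusp. When it is
placed at infinity, we have $x\in\R/d_j\Z$, and the edges at $j$ are
the lines $x\in\Z$. We orient the cusps $1,2,3$ compatibly along the
edges $12$ and $23$.

Fix a small $\ell>0$ and put $V_0=\ell^{-2}$. In each cusp consider the
metric
\begin{equation}
ds^2=V(w)^{-2}dw^2+4V(w)^{-1}dx^2 .
\end{equation}
It is the hyperbolic one if $w=2y^2$ and $V=2w$. We keep $V=2w$ while
$V\le V_0/4$. We continue $V$ as a smooth concave function which
increases strictly until it reaches $V_0$, and is then constant on an
interval of large length $W$. This interval gives a flat cylinder. The
part of the surface before the cylinders is denoted by $\Sigma$. It has
geodesic boundary, and its curvature is nonpositive because
$V'V^{-1/2}$ does not increase.

For $j\ne0$ we close the cylinder by a {\it cap}, on which $V$ runs
from $V_0$ to $\infty$ and $dw=\rho(V)\,dV$. Here $\rho>0$ is smooth,
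$$
\rho(V_0+s)=\frac1{s\log^2s}\ \mbox{ for small } s,\qquad
\rho(V)=\frac{d_j}{2\pi\sqrt V}\ \mbox{ for large } V .
$$
The first condition gives a smooth junction, and the second gives a
flat disc around the pole. For $j=0$ we close the cylinder by a {\it
bulb}. This is a large round sphere with a small disc $D$ removed,
joined to the cylinder by an annulus of revolution whose parallels grow
strictly towards the sphere.

In a cusp let $L=2\dot x/V$ be half of the Clairaut integral of a unit
speed geodesic. A geodesic coming from $\Sigma$ crosses the cylinder if
$|L|<\ell$, is asymptotic to $\partial\Sigma$ if $|L|=\ell$, and turns
back inside $\Sigma$ if $|L|>\ell$. Let $\xi^-$ be the backward end, on
the line $y=0$, of the hyperbolic geodesic along which it arrives. Let
$\xi^+$ be the forward end of the one along which it leaves. We call
$\xi^\pm$ the phases. Integrating up to the turning point, we get
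\begin{equation}\label{twist}
\xi^+=\xi^-+\Theta_j(L),\qquad
\Theta_j(L)=\int_0^{w(L)}\frac{L\,dw}{\sqrt{1-L^2V(w)}} .
\end{equation}
Modulo $d_j$ the function $\Theta_j$ is odd and smooth on $|L|<\ell$.
If $W$ is large, then on this interval
\begin{equation}\label{stiff}
\Theta_j'\ge(\ell-|L|)^{-3/2},\qquad
|\Theta_j^{(n)}|\le C_n(\ell-|L|)^{-1/2-n}\quad(n\ge1).
\end{equation}
Indeed, the cylinder contributes $W(1-L^2/\ell^2)^{-3/2}$ to
$\Theta'_j$. The other annuli with $V\le V_0$ which are crossed
completely contribute positive terms, and the far hemisphere of the
bulb contributes zero. A cap contributes
$\sqrt s\int_0^1\rho(V_0+su)(1-u)^{-1/2}du$ to $\Theta_j$, where $L>0$
and $s=L^{-2}-V_0$. Its $n$th derivative is $O(s^{-1/2-n})$.

For $\ell<L\le2\ell$ write $\Theta_j=\int_0^E w'(E-u)u^{-1/2}du$, where
$E=L^{-2}$ and $w'=dw/dV$. Since $w'$ does not decrease and
$w'(0)=1/2$,
\begin{equation}\label{refl}
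|\Theta_j'(L)|\ge L^{-2}\qquad(\ell<|L|\le2\ell).
\end{equation}

We shall change this flow in two ways, and show in Section 5 that both
changes come from a metric. First, we change $\Theta_1,\Theta_2,\Theta_3$
on $|L|<\ell$, keeping them odd. Second, fix a closed disc
$B\subset\{0<L<\ell/2\}$ in the annulus of pairs $(\xi^-,L)$ at the
vertex $0$. Let $G$ be an area-preserving map close to the identity and
supported in $B$. We apply $G$ after each arrival at $0$ and
$\iota G^{-1}\iota$ before each departure from $0$, where
$\iota(\xi,L)=(\xi,-L)$. The system remains reversible.

A {\it site} is a visit to a cusp with $|L|\le\ell$. It is {\it
critical} if $|L|=\ell$; an orbit can only begin or end at such a site.
At other sites the two phases are related by $\xi^+=\xi^-+\Theta_j(L)$.
A {\it link} is the passage from a site to the next one, including the
maps $G$ and $\iota G^{-1}\iota$ where they apply. An {\it edge link}
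goes directly from a cusp to an adjacent cusp of the Farey
tessellation. The area $d\xi\,dL$ on sites is invariant.

\begin{proposition}
Let $\ell$ be small and $G$ be $C^1$-close to the identity. The links
near a given one are parametrized by the values $L,L'$ at their ends,
and their phases are $-\partial_1S$ and $\partial_2S$ for a function
$S(L,L')$. The numbers $\alpha=S_{11}$, $\beta=S_{12}$, $\gamma=S_{22}$
satisfy
$$
|\alpha|,|\gamma|\le10^{-3},\qquad
\big||\beta|-1\big|\le10^{-3}\ \mbox{for edge links},\qquad
0<|\beta|\le0.251\ \mbox{otherwise}.
$$
Along each edge there are links with all $L,L'\in[-\ell,\ell]$, and
their phases are within $O(\ell)$ of the integers marking the edge.
\end{proposition}

\pf
Consider a hyperbolic geodesic going from the cusp $\infty$ to the cusp
$a/q$. The difference of its ends is $1/L$. The new coordinate is
$a'/q\mp q^{-2}(x-a/q)^{-1}$, the sign depending on the orientations.
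For the upper sign and $b=\xi^+-a/q$ this gives $L'=q^2b(Lb-1)$. Taking
the small root $b$, we find
\begin{equation}\label{link}
S=\Lambda\Big(\pm\frac{LL'}{q^2}\Big)-\frac aqL+\frac{a'}qL',\qquad
\Lambda'(u)=\frac2{1+\sqrt{1+4u}} .
\end{equation}
Hence $\alpha,\gamma=O(\ell^2)$ and $\beta=\pm q^{-2}(1+O(\ell^2))$.
Edges correspond to $q=1$.

A general link consists of such pieces separated by visits with
$\ell<|L|\le2\ell$. The equations (\ref{twist}) for the intermediate
momenta have a tridiagonal Jacobian matrix. By (\ref{refl}) its
diagonal entries exceed $\ell^{-2}/5$ in modulus, while the adjacent
entries are nonzero and less than $2$ in modulus. Its inverse has norm
$O(\ell^2)$ and nonzero off-diagonal corner entries. Eliminating these
momenta gives $\alpha,\beta,\gamma=O(\ell^2)$ and $\beta\ne0$. Finally,
$G$ changes $\alpha,\gamma$ uniformly little and multiplies $\beta$ by
a factor close to one.
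\endpf

For a variation of an orbit (a tangent vector carried along it) put
$\eta_i=dL_i$ and $\sigma_i=d\xi_i^+/dL_i$ at the $i$th site. Then
\begin{equation}\label{ric}
\eta_{i+1}=-\frac{\sigma_i+\alpha_i}{\beta_i}\,\eta_i,\qquad
\sigma_{i+1}=\Theta'(L_{i+1})+\gamma_i-\frac{\beta_i^2}{\sigma_i+\alpha_i}.
\end{equation}
The {\it Dirichlet variation} from the site $i$ has $\eta_i=0$ and
$\eta_{i+1}=1$, and for it we set $\sigma_i=+\infty$. A variation is
{\it positive} on a piece of an orbit if $\beta_i\eta_i\eta_{i+1}<0$,
that is, $\sigma_i+\alpha_i>0$, on all its links; we allow $\eta=0$ at
the first site. A {\it connection} is a finite orbit which begins and
ends at critical sites.

\section{Creation of an island}

We construct systems $\Sy_0,\Sy_1,\dots$, where $\Sy_0$ is the initial
flow with $G={\rm id}$. Step $k$ produces a compact set $T_k$ of
noncritical sites, called a tube, near which nothing is changed
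afterwards. It starts from a connection $v$ of $\Sy_{k-1}$ with the
following properties. Such connections exist by Proposition 5.

(a) It goes from the vertex $3$ to the vertex $1$ and has $L=\ell$ at
both ends. Its first and last links follow edges not containing $2$.

(b) The Dirichlet variations from both ends are positive. Hence the
nearby orbit segments have a generating function $S_3(L,L')$, as in
Proposition 1.

(c) $|\partial_1^2S_3|,|\partial_2^2S_3|<2\cdot10^{-3}$ and
$\partial_1\partial_2S_3<0$ at $(\ell,\ell)$.

(d) It has a site in the interior of $B$, outside $T_1,\dots,T_{k-1}$.

Let $S_1,S_2$ be the functions (\ref{link}) for the edges $12$ and
$23$. Indices $j$ are now taken modulo $3$. Choose a small
$\eps=\eps_k\le\eps_{k-1}/10$, where $\eps_0=\ell/10$, and put
$$
\ell_k=\ell-\eps,\qquad \delta=\delta_k=\eps|\log\eps|^{-6},\qquad
t=|L|-\ell_k .
$$
The constants below may depend on $v$, but not on $\eps$ unless we say
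so. The {\it $k$-window} consists of the sites at the vertices $1,2,3$
with $|t|\le\delta$. Such a site is {\it $k$-soft} if
$|t|\le\eps^{7/5}$. A {\it $k$-leg} is a segment described by one of
$S_1,S_2,S_3$ with both end momenta in $[\ell_k-\delta,\ell_k+\delta]$,
or the reverse of such a segment. Legs near $v$ or its reverse are
called long.

The tube $T_k$ is the set of all sites of $k$-legs. For small $\eps$
its area is less than $2^{-k-1}{\rm area}(B)$, and the $k$-window
contains no sites of earlier tubes and no interior sites of $k$-legs.

Put $(e_1,e_2,e_3)=(1,-\sqrt2,1)$. At the ends of a leg from $j$ to
$j+1$ write $\eta=e_ju$ and $\eta'=e_{j+1}u'$. Then
$$
d^2S_j=b(u-u')^2+au^2+a^*u'^2,\qquad
b=-e_je_{j+1}\partial_1\partial_2S_j>0,
$$
with coefficients depending on $t,t'$. Let $a_0,a_0^*$ be the values of
$a,a^*$ at $t=t'=0$, let $r^2=t^2+t'^2$, and write
$a+a^*=a_0+a^*_0+lt+l^*t'+O(r^2)$. Set
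$$
\kappa_j(t)=-a_0-lt+Nt^2,\qquad \kappa_j^*(t')=-a_0^*-l^*t'+Nt'^2 .
$$
For a large fixed $N$ and small $\eps$ we have on all legs
\begin{equation}\label{conv}
Q:=d^2S_j+\kappa_ju^2+\kappa_j^*u'^2\ \ge\
c\,\big[(u-u')^2+r^2(u^2+u'^2)\big],\qquad c>0 .
\end{equation}
Indeed,
$$
Q=b(u-u')^2+O(r)(u^2-u'^2)+O(r^2)u'^2+N(t^2u^2+t'^2u'^2).
$$
The two middle terms are at most $\frac b4(u-u')^2+Cr^2(u^2+u'^2)$ in
modulus, and $r^2(u^2+u'^2)\le3(t^2u^2+t'^2u'^2)+2r^2(u-u')^2$.

Define cubic polynomials $p_j(t)$ by
$$
p_j'=e_j^{-2}(\kappa_j+\kappa_{j-1}^*)+\eps^{-3}t^2,\qquad
p_j(0)\equiv-(\partial_2S_{j-1}+\partial_1S_j)(\ell_k,\ell_k)\pmod{d_j},
$$
with $|p_j(0)-\Theta_j(\ell_k)|\le d_j$. In obvious notation
$p_j'(0)=e_j^{-2}(b_j+b_{j-1})-\alpha_j-\gamma_{j-1}$. This exceeds
$1.405$, because $b_1,b_2\ge0.999\sqrt2$. Take an even cutoff function
$\chi$, equal to $1$ on $[0,\frac12]$, nonincreasing on $[0,1]$ and
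supported in $(-1,1)$. Add to $\Theta_j$ the function
$\vartheta=\chi(t/\delta)(p_j-\Theta_j)$, extended oddly to $L<0$. By
(\ref{stiff}),
\begin{equation}\label{size}
|\vartheta^{(n)}|\le C_n\,\eps^{-3/2}\delta^{1-n}\qquad(n\ge0).
\end{equation}
On the window $p_j'=O(\eps^{-1})$, whereas the old $\Theta_j'$ exceeds
$(2\eps)^{-3/2}$. Since $\eps^{-3/2}\delta\to\infty$, the old
$\Theta_j-p_j$ has the sign of $t$ where $\chi'\ne0$. So the term
containing $\chi'$ is nonnegative, and the new function satisfies
\begin{equation}\label{soft}
\Theta_j'\ge p_j'\ge1.4+\eps^{-3}t^2\qquad(|t|\le\delta).
\end{equation}
In particular, $\Theta'\ge\eps^{-1/5}\ge200$ at window sites which are
not soft. The three legs with $t=0$ now form a periodic orbit. We
denote by $o$ its site corresponding to (d).

A {\it $k$-run} is a maximal chain, finite or infinite, of at least
three consecutive $k$-legs of an orbit, any two adjacent legs meeting
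at a $k$-soft site. The ends of its legs are its {\it junctions}. The
next proposition applies to all steps made so far.

\begin{proposition}
The first and last sites of a run, if they exist, are not soft. Three
consecutive soft sites joined by two edge links are interior junctions
of one run.
\end{proposition}

\pf
At $k$-soft sites $\Theta_j=\pm p_j(0)+O(\eps_k^{6/5})$, and
$\eps_k^{6/5}=o(\delta_k)$. Hence a $k$-leg with two soft ends is
preceded and followed by $k$-legs. This proves the first claim. For the
second it remains to show that the two links are $k$-legs for one $k$.

The number $p_j(0)$ is within $O(\ell)$ of an integer $n_j$, the offset
between the edges along which the periodic orbit arrives at $j$ and
leaves it. By (a), $n_1$ and $n_3$ are nonzero modulo the degree, and
$n_2\equiv\pm2\pmod6$. If the middle site were at $1$ or $3$, both its
neighbours would be at $2$, and the offset would be zero. So it is at
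$2$. Let it be $k$-soft, with momentum $L'$. Reversing time if
necessary, we assume that $L'>0$. Then the offset is $n_2$, so the
vertices are $1,2,3$ in this order.

Let $L,L''$ be the other two momenta. By (\ref{twist}) and
(\ref{link}),
$$
L\Lambda'(LL')+L''\Lambda'(L''L')
=2\ell_k\Lambda'(\ell_k^2)+O(\eps_k^{6/5}).
$$
The derivative of $L\Lambda'(LL')$ in $L$ is $1+O(\ell^2)$. Therefore
$(\ell-L)+(\ell-L'')$ lies between $1.9\,\eps_k$ and $2.1\,\eps_k$.
Each summand either exceeds $\ell$ or is within one per cent of some
$\eps_m$. Since $\eps_{m+1}\le\eps_m/10$, both sites are $k$-soft and
have positive momenta.
\endpf

We complete step $k$ by changing $G$. Let $P$ be the return map along
the periodic orbit, defined on sites near $o$.

\begin{proposition}
For small $\eps$ there is an arbitrarily $C^\infty$-small change of
$G$, supported arbitrarily near $o$, with the following properties.

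1) In some coordinates $X,Y$ centered at $o$, the map $P$ is the
time-one map of the Hamiltonian
$$
K=\tfrac12Y^2-(h(X)^2-\nu^2)^2,\qquad h(0)=0,\quad h'>0,\quad \nu>0,
$$
on a neighbourhood of the disc $\Delta=\{|h|\le\nu,\ K\le0\}$. The
union of the orbits through $\Delta$ and their reverses is called the
$k$th island.

2) Take a $k$-run outside this island, a junction $m$, and a nonzero
variation. Assume that either $\eta_m=0$, or $m$ is the first site of
the run and $\sigma_m\ge\frac12\eps^{-1/5}$. Then the variation is
positive on the rest of the run. If the run has a last site $n$, then
$\sigma_n\ge\frac12\eps^{-1/5}$ and $|\eta_n|\ge2|\eta_m|$. Otherwise
$|\eta_i|\to\infty$. In both cases $|\eta_i|\ge c_k|\eta_m|$ on the
rest of the run, where $c_k>0$ depends only on the choices made up to
step $k$.
\end{proposition}

\pf
We consider runs with $L>0$ at the junctions. The argument is symmetric
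under time reversal, so it also covers the other runs.

{\it The monotone quantity.} At a junction at the vertex $j$ put
$$
\phi^+=e_j\,d\xi^+-\kappa_ju,\qquad
\phi^-=e_j\,d\xi^-+\kappa^*_{j-1}u,\qquad J^\pm=\phi^\pm u .
$$
By (\ref{soft}), $\phi^+=\phi^-+\mu u$ with $\mu\ge e_j^2\eps^{-3}t^2$.
On a leg, with primes marking its end, $\phi^+=-\frac12\partial_uQ$ and
$\phi'^-=\frac12\partial_{u'}Q$. Thus
\begin{equation}\label{mono}
J^+=J^-+\mu u^2,\qquad J'^-=J^++Q .
\end{equation}
The form $Q$ is close to $b(u-u')^2$. So $u\ge0$ and $\phi^+\ge0$ imply
$u'>0$, and $u,u'\ge0$ imply
\begin{equation}\label{upper}
J'^-\le Cu'^2 .
\end{equation}
Consequently, wherever (\ref{conv}) holds, the condition
$u,\phi^\pm\ge0$ is preserved and $J$ does not decrease. Moreover, if
$u\ge0$ and $u'>0$ on a long leg, then by (b) and (c) the variation is
a sum of multiples of the two Dirichlet variations with the same signs.
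So it is positive inside the leg, and $|\eta_i|\ge cu'$ there.

{\it The normal form.} On the periodic orbit $Q=b(u-u')^2$ and $\mu=0$.
Hence $dP(o)$ is a nontrivial unipotent matrix, with eigenvector
$u\equiv1$. The Taylor series of $P$ is then the exponential of a
formal Hamiltonian field, and the quadratic part of the Hamiltonian may
be taken to be $Y^2/2$. All monomials divisible by $Y$ lie in the image
of $Y\partial_X$, so those of degree at least three can be removed. By
Borel's lemma, there are smooth area-preserving coordinates in which
$P$ agrees to infinite order with the time-one map $\Phi$ of
$Y^2/2-U(X)$, where $U=O(X^3)$.

Cut off the flat generating function of $\Phi P^{-1}$ in a small disc,
and compose $G$ with the resulting map. The sites of $v$ and of its
reverse are all distinct, so a long leg meets this change at most once.
The change is $C^\infty$-small and alters $d^2S_3$ by an arbitrarily
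small multiple of $r^2$. Thus (\ref{conv}) survives, and we may assume
that $P=\Phi$ near $o$.

Points of period $n$ near $o$ correspond to critical points of the
action, a function of $3n$ momenta obtained by adding the $S_j$ and
primitives of the $p_j$ (suitably lifted). Its Hessian is
$\sum Q+\sum\mu u^2$, so it is strictly convex. Hence no periodic orbit
except $o$ stays near $o$. For $n=1$ the Hessian has corank one at the
origin, and by (\ref{conv}) the action exceeds its minimum by at least
$c|t|^4$. After the two nondegenerate variables are eliminated, the
minimum therefore has order exactly four. So $o$ is a fixed point of
multiplicity three. The components of $\Phi-{\rm id}$ generate the
ideal $(Y,U')$, whence $U\sim c'X^4$ with $c'\ne0$. If $c'<0$, then $o$
is surrounded by closed level curves with periods tending to infinity,
and some of them carry periodic points. Therefore $c'>0$ and
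$U=h(X)^4$.

{\it The island.} Fix a small square $\Pi=\{|X|,|Y|\le\varrho\}$. Put
$U_\nu=(h^2-\nu^2)^2$, and replace $U$ by $U_\nu$ in the Hamiltonian,
cutting off the difference by a fixed function equal to one well beyond
$\Pi$. Change $G$ so that $P$ becomes the new time-one map. This change
tends to zero in $C^\infty$ as $\nu\to0$, and 1) holds. Inequality
(\ref{conv}), with a smaller $c$, can now fail only on long legs
through a neighbourhood of $o$ which shrinks to $o$ as $\nu\to0$. We
call this neighbourhood the core.

{\it Passages.} A passage is a maximal piece of a $P$-orbit in
$\Pi\setminus\Delta$ which meets the core, together with the
corresponding long legs and the legs between them. For small $\nu$ it
runs close to the curves $Y=\pm\sqrt2h^2$. It has an entrance and an
exit near $|X|=\varrho$, except that one of them is missing if $K=0$.
We claim that along it there is a variation with $u^*>0$ such that
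\begin{equation}\label{star}
\phi^*/u^*\le-c\ \mbox{ at the entrance},\qquad
\phi^*/u^*\ge c\ \mbox{ at the exit}.
\end{equation}
Moreover, $u^*$ is at most a constant times its value at either end,
and $u^*\to0$ towards a missing end. Here and in the rest of the
discussion of passages the constants may depend on $\eps$ and $\varrho$.

To see this, consider $\ddot Z=U_\nu''(X)Z$ along the Hamiltonian
trajectory. If $K\ge0$, take $Z=|Y|$. If $K<0$, the trajectory stays in
$|h|>\nu$, where
$$
U_\nu''=(12h^2-4\nu^2)h'^2+4h(h^2-\nu^2)h''\ge0,
$$
and we take the solution with $Z=1$, $\dot Z=0$ at the turning point.
In both cases $Z>0$, $|\dot Z|\le C\varrho Z$, and $Z$ has the stated
bounds. The vector $(Z,\dot Z)$ is close in direction to the
eigenvector of $dP(o)$. So, after a choice of sign, it gives a
variation with $u^*$ comparable to $Z$.

Suppose that the first inequality in (\ref{star}) fails for a sequence
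of passages with $\nu\to0$ and $c\to0$. Normalize $u^*=1$ at the
entrance. In the limit we get a bounded variation along an orbit of
$\Phi$ tending to $o$, with $J^+\ge0$ initially. For $\Phi$ inequality
(\ref{conv}) holds everywhere. By (\ref{mono}), $J$ becomes positive
and does not decrease. It is bounded, so $\sum Q<\infty$ and
$u-u'\to0$. Since also $t\to0$, we get $\phi^\pm\to0$ and $J\to0$, a
contradiction. The second inequality follows by reversing time.

For any variation the Wronskian
$$
{\cal W}=\phi u^*-\phi^*u=b\,(u'u^*-uu^{*\prime})
$$
is constant along the passage. Let $u,\phi^+\ge0$ at the entrance. Then
${\cal W}>0$, so $u/u^*$ increases and $u$ stays positive. Since
$$
J={\cal W}\,u/u^*+u^2\phi^*/u^*,
$$
(\ref{star}) shows that $J$ at the exit is not less than its value
$J_0$ at the entrance. Inside the passage
$u'\ge{\cal W}/(bu^*)\ge c\sqrt{J_0}$, and $u\to\infty$ if there is no
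exit. If instead $u=0$, $u'>0$ on some leg of the passage, then again
${\cal W}>0$. So $u$ stays positive, and either $\phi^->0$ at the exit
or $u\to\infty$.

{\it Conclusion.} Under either hypothesis of 2) we may assume that
$u,\phi^+\ge0$ at $m$, and $J_m^+\ge c\,\eps^{-1/5}\eta_m^2$. We have
shown that the variation is positive and that $J$, read outside
passages, does not decrease. The bound $|\eta_i|\ge c_k|\eta_m|$
follows. At a last site, (\ref{upper}) gives $Cu_n^2\ge J_m^+$ with $C$
independent of $\eps$, so $|\eta_n|\ge2|\eta_m|$. This site is not
soft, so $J_n^-\ge0$ gives $\sigma_n\ge\eps^{-1/5}-C$.

If there is no last site, then either the run ends with a passage
without exit, or it has infinitely many long legs outside passages. On
these legs $r$ is bounded below. By (\ref{conv}), (\ref{mono}) and
(\ref{upper}), each of them multiplies $J$ by at least a fixed factor
greater than one. In both cases $|\eta_i|\to\infty$.
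\endpf

\section{The flow outside the islands}

Consider $\Sy_k$, $k\ge0$. For $l<m$ an $l$-run contains no site of the
$m$-window. So if it meets an $m$-run, it lies inside one long leg of
the latter. Two different $m$-runs can share only end sites. Thus every
run lies in a unique run which is maximal under inclusion, and maximal
runs have disjoint interiors. We call a site {\it free} if it is not
interior to any run. Critical sites and the ends of maximal runs are
free.

\begin{proposition}
On an orbit of $\Sy_k$ outside the islands, the Dirichlet variation
from any site is positive. If the orbit continues forever, then
$|\eta_i|\to\infty$. At free sites $\sigma\ge0.55$. The quantity equal
to $|\eta|$ at soft sites and to $3|\eta|$ at other sites grows by a
factor of at least $1.2$ from each free site to the next one.
\end{proposition}

\pf
First let the initial site be free or a junction of a maximal run. We
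show by induction that at each later free site

1) $\sigma\ge97$ if the site is not soft, and
$\sigma\ge\frac12\eps_l^{-1/5}$ if in addition it is in the $l$-window;

2) $\sigma\ge1.25$ if it is soft and is not reached by an edge link
from a soft site;

3) $\sigma\ge0.55$ in the remaining case.

For the last site of a maximal run this is Proposition 3. Any other
free site has a free predecessor, where $\sigma\ge0.55$, and we use
(\ref{ric}) and Proposition 1. They give $\sigma\ge\Theta'-3$, which
implies 1) by (\ref{stiff}) and (\ref{soft}). In case 2) the term
subtracted in (\ref{ric}) is at most $0.251^2/0.549$ or $1.003/96$, so
$\sigma\ge1.399-0.115$. In case 3) the predecessor is the initial site
or falls under case 2), by Proposition 2. Hence
$\sigma\ge1.399-1.003/1.249>0.55$.

On a link between free sites, $|\eta|$ is multiplied by at least $96$
after a site of type 1) and by at least $1.24$ after a site of type 2).
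After a site of type 3) the factor is at least $2$, unless the link is
an edge link. In that case it is at least $0.54$, and the next site is
not soft, again by Proposition 2. Across a maximal run the factor is at
least $2$. Together with Proposition 3, this proves all the assertions.

If the initial site is inside a long leg of a maximal run, compare with
the Dirichlet variation from the beginning of this leg. The recursion
(\ref{ric}) is monotone in $\sigma$, so the later start gives larger
$\sigma_i$ and faster growth.
\endpf

\begin{proposition}
Let $O$ be a nonempty open set of noncritical sites disjoint from the
islands of $\Sy_k$. Then $\Sy_k$ has a connection which meets $O$ and
has the properties (a)--(d) required for step $k+1$.
\end{proposition}

\pf
Take an arc of outgoing data $(\xi^+,L)$ with constant
$L\in[-\ell,\ell]$, disjoint from the islands. We claim that the
forward orbit of one of its points ends at a critical site. Suppose
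not, and suppose that the $n$th site is defined on the whole arc.

Lift the rays leaving this site to the universal cover of $\Sigma$.
Those which cross a given boundary line form an open set. By convexity
of the distance, a ray on the frontier of this set is asymptotic to the
line, and we have excluded this. So either the next site is defined on
the whole arc, or all the rays stay in $\Sigma$ forever.

In the second case each ray determines an end of the cover, which is
quasi-isometric to a tree. The space of ends is totally disconnected,
so this end is constant, and any two of the rays stay at bounded
distance. On the other hand, the $n$th site is then free, so
$\sigma\ge0.55$. For $y\le1$ the outgoing geodesic is
$x=\xi^+-Ly^2+O(L^3)$. Its normal Jacobi field is therefore close to
$y^{-1}d\xi^+-y\,dL$, and grows in modulus as the geodesic descends
through $y=1/2$. The map $G$ is too small to affect this. In
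nonpositive curvature nearby rays then diverge, a contradiction.

Thus all sites are defined on the whole arc. By Proposition 4, $L_n$ is
monotone along the arc, so $\int|\eta_n|\le2\ell$, where $\eta_n$ is
the derivative along the arc. But $|\eta_n|\to\infty$ pointwise. This
contradicts Fatou's lemma and proves the claim.

By the claim, an orbit through $O$ ends at a critical site. Then the
backward orbits of a whole arc of critical sites meet $O$. Applying the
claim to the reverse of this arc, we obtain a connection through $O$.
In the same way we obtain one through the interior of $B$ minus the
tubes. By Proposition 4 all connections have property (b).

Suppose that one connection ends, and another begins, at the vertex $j$
with the same momentum $\pm\ell$. Let $S,S'$ be their generating
functions. With the outer momenta fixed, the equation
$$
\partial_2S(\cdot,L)+\Theta_j(L)+\partial_1S'(L,\cdot)\equiv0\pmod{d_j}
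$$
has solutions arbitrarily close to $\pm\ell$, since $\Theta_j$ is
unbounded there. So the two connections can be glued into one which is
arbitrarily close to their union. Every edge gives connections with all
four choices of signs. Joining our two connections by edge paths, we
get (a) and (d).

We may take the first and last interior sites so close to critical that
they lie in no run and have very large $\Theta'$. Then (\ref{ric}) and
$\sigma\ge\Theta'-3$ give the first two inequalities of (c). By (b),
the sign of $-\partial_1\partial_2S_3$ is the product of the signs of
$-\beta_i$ over the links. A circuit around a triangle preserves
orientation and has three links. By (\ref{link}), inserting it changes
this sign. So the last condition of (c) can also be met.
\endpf

Fix a countable base $O_1,O_2,\dots$ of nonempty open sets of
noncritical sites. If $O_k$ misses the islands of $\Sy_{k-1}$, we make
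step $k$ with a connection through $O_k$; for small $\eps_k$ the new
island meets $O_k$. Otherwise we use any connection given by
Proposition 5. We take the successive changes of $G$ so small that they
converge in $C^\infty$ to a map as close to the identity as we wish.
Later steps do not affect earlier tubes. Hence {\it the islands of the
limit system are dense in the set of sites}.

\section{Realization by a Riemannian metric}

\begin{proposition}
If each $\eps_k$ is chosen small enough, then the limit functions
$\Theta_1,\Theta_2,\Theta_3$ are given by (\ref{twist}) for $C^\infty$
caps smoothly attached to the cylinders.
\end{proposition}

\pf
Regard the change $\vartheta$ made at step $k$ as a function of
$E=L^{-2}$. Its support has length $O(\delta)$ and lies at a distance
of order $\eps$ above $V_0$. By Abel's inversion formula, this change
is produced by adding to $\rho$ the function
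$$
\rho_k(V)=\frac1\pi\int_{V_0}^V\frac{\vartheta'(E)\,dE}{\sqrt{V-E}} .
$$
It vanishes below the support of $\vartheta$, and above the support it
equals $-\frac1{2\pi}\int\vartheta(E)(V-E)^{-3/2}dE$. Put $s=V-V_0$. By
(\ref{size}), $|\rho_k^{(n)}|\le C_n\eps^{-3/2}\delta^{1/2-n}$
everywhere, and $|\rho_k^{(n)}|\le C_n\eps^{-3/2}\delta^2s^{-3/2-n}$
for $s\ge C\eps$. Together these give
$$
|\rho_k^{(n)}|\le C_n|\log\eps|^{-1}\,s^{-1-n}|\log s|^{6n-2}
\qquad(0<s\le\tfrac12).
$$
For $s\ge\frac12$, $V^{3/2}\rho_k$ is a smooth function of $1/V$, up to
$1/V=0$, and it tends to zero in $C^\infty$ as $\eps\to0$.

Choose $\eps_k$ so that the numbers $C_n|\log\eps_k|^{-1}$, $n\le k$,
and the $C^k$ norm of the latter function are less than a small
multiple of $2^{-k}$. Then $\tilde\rho=\rho+\sum\rho_k$ is smooth and
lies between $\rho/2$ and $2\rho$. The function $\sqrt V\tilde\rho$ is
smooth in $1/V$ and equals $d_j/2\pi$ at $1/V=0$. As $1/V$ is
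proportional to the squared radius of a parallel, the new cap is smooth
at the pole. Near the cylinder
$$
\frac{d^nV}{dw^n}=\Big(\frac1{\tilde\rho}\frac d{ds}\Big)^ns
=O\big(s|\log s|^{m_n}\big)\to0\qquad(n\ge1)
$$
for some exponents $m_n$. So the junction is smooth as well.
\endpf

\begin{proposition}
If $G$ is sufficiently $C^\infty$-close to the identity, there is a
small conformal change of the spherical part of the bulb with the
following properties.

1) Geodesics with $|L|<\ell$ pass through the bulb as prescribed in
Section 2.

2) There is a smooth first integral $I_0$ on $SM$ which vanishes on all
geodesics meeting $\Sigma$. Over the bulb, apart from a closed set of
measure zero, each vector either has $dI_0\ne0$ or belongs to a
geodesic crossing the cylinder.
\end{proposition}

\pf
We work on the whole sphere, scaled to radius one, with metrics
$e^{2f}ds^2$. The function $f$ vanishes on a disc $D'$, slightly larger
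than $D$ and smaller than a hemisphere. Let $C_z$ be the oriented great
circle with pole $z$. The unit bundle is ${\cal F}=\{(z,x):x\in C_z\}$.
By following geodesics from the cylinder we identify $B$ with a disc of
poles; this preserves area up to a constant factor, and
$B\cap(-B)=\emptyset$. We need a geodesic leaving $D'$ along $C_z$,
$z\in B$, to come back along $C_{G(z)}$. Reversibility then gives the
required map on $-B$.

{\it The family of curves.} Choose a smooth weight $\chi\ge0$ on
${\cal F}$, even in $z$ and not identically zero on any $C_z$. We
require it to be supported over the interior of $D'$ whenever $C_z$
meets a fixed neighbourhood of $D$. Curves near $C_z$ have the form
$x\cos\varphi(x)+z\sin\varphi(x)$, $x\in C_z$. Call $z$ the center of
the curve if $\int_{C_z}\chi\varphi x=0$. The Gram matrix of the two
coordinates of $x$ with weight $\chi$ is invertible, so each curve near
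a great circle has a unique nearby center.

A curve which is critical for length among curves with center $z$
satisfies an ordinary differential equation with a multiplier
$\mu\perp z$. At $f=0$ the linearized problem is
\begin{equation}\label{lin}
-\ddot\varphi-\varphi=\chi\,\langle\mu,x\rangle,\qquad
\int\chi\varphi x=0,
\end{equation}
and its only periodic solution is $\varphi=0$, $\mu=0$. So for small
$f$ there is a unique nearby critical curve $c_z$, and $c_{-z}$ is its
reverse. The tangent directions of these curves fill ${\cal F}$
diffeomorphically. Let $\pi_f:{\cal F}\to S^2$ send a direction tangent
to $c_z$ to $z$, and let $A_f(z)+2\pi$ be the length of $c_z$.

These objects are obtained by integrating a differential equation over
a bounded interval, solving four nondegenerate equations for the
initial data and $\mu$, and composing and inverting diffeomorphisms.
Hence they are smooth tame functions of $f$ \cite[Part II]{H}. The
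function $A_f$ is even. Since $c_z$ is critical, its derivative in the
direction $\dot f$ is $\int_{c_z}\dot f$.

{\it Every small even function is of the form $A_f$.} Take a smooth
$\psi$ vanishing on $D'$ with $\psi(x)+\psi(-x)=1$, and put $f=\psi g$,
$g\in C^\infty(S^2)$. We use the Nash--Moser theorem in the following
form: a smooth tame map of tame Fr\'echet spaces whose derivative has a
smooth tame family of right inverses has a smooth local right inverse
\cite[Part III, Theorem 1.1.3]{H}.

For an even function $u$ let $\dot g(x)$ be the integral of
$u\circ\pi_f$ over the directions at $x$. The corresponding variation
of $A_f(z)$ is a weighted integral of $u(z')$ over $x\in C_z$ and
$\theta\in S^1$. Here $z'$ is the image under $\pi_f$ of the tangent to
$c_z$ turned by $\theta$. We have $z'=z$ for $\theta=0$ and $z'=-z$ for
$\theta=\pi$. So the component of $z'$ orthogonal to $z$ is smoothly
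divisible by $\sin\theta$, and
$z'=z\cos\theta'+(x'\times z)\sin\theta'$, where
$(z,x,\theta)\mapsto(z,x',\theta')$ is a diffeomorphism close to the
identity. After this change of variables the variation is
$$
{\cal T}_au(z)=\int_{C_z}\int_{S^1}a(z,x,\theta)\,
u\big(z\cos\theta+(x\times z)\sin\theta\big)\,d\theta\,dx,
$$
where $a\in C^\infty({\cal F}\times S^1)$ is a smooth tame function of
$f$. It suffices to invert ${\cal T}_a$ tamely on even functions.

For any smooth $a$ the kernel of ${\cal T}_a$ is, in polar coordinates
about $\pm z$, a smooth function divided by the radius, with leading
term even in the direction. The Calder\'on--Zygmund estimate for its
first derivatives gives
$\|{\cal T}_au\|_{H^1}\le C\|a\|_{C^m}\|u\|_{L^2}$ for some $m$. For
$f=0$ the operator is half the square of the Funk transform, by the
choice of $\psi$. On harmonics of degree $2n$ the Funk transform has a
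nonzero eigenvalue of order $n^{-1/2}$. Therefore
${\cal T}_a:L^2\to H^1$ is invertible on even functions for $f=0$, and
hence for small $f$.

An infinitesimal rotation $R$ satisfies
$R{\cal T}_au={\cal T}_{Ra}u+{\cal T}_aRu$. Iterating this identity
(first with difference quotients) shows that the inverse preserves
smoothness and that
$$
\|u\|_{H^s}\le C_s\Big(\|{\cal T}_au\|_{H^{s+1}}+
\sum_{i=1}^s\|a\|_{C^{m+i}}\|u\|_{H^{s-i}}\Big).
$$
For $a$ bounded in $C^{m+1}$, interpolation and induction on $s$ yield
$$
\|u\|_{H^s}\le C_s\big(\|{\cal T}_au\|_{H^{s+1}}+
\|a\|_{C^{m+s}}\|{\cal T}_au\|_{H^1}\big).
$$
So the family of inverses is tame, and therefore smooth tame
\cite[Part II, Theorem 3.1.1]{H}. The Nash--Moser theorem applies.

{\it The choice of $A_f$.} At $c_z$ the differential of length is the
composition of the differential of the center with the covector
$\lambda=dA_f(z)$. Let $C_z$ pass near $D$. Then the center depends
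only on the arc in $D'$, so $c_z$ is a geodesic outside this arc. The
arc itself is determined by $(z,\lambda)$, independently of $f$. It
enters $D'$ along a great circle $C_{z^-}$ and leaves along a great
circle $C_{z^+}$, and it lies on $C_z$ if $\lambda=0$.

By (\ref{lin}) and the invertibility of the Gram matrix,
$(z,\lambda)\mapsto(z^+,z^-)$ is a diffeomorphism from a neighbourhood
of the zero section to a neighbourhood of the diagonal. The
differential of the length of the arc is $\lambda\,dz$ plus the
difference of the Liouville forms at its ends. Thus $d\lambda\wedge dz$
is, up to sign, the difference of the area forms at $z^+$ and $z^-$. It
follows that the graph $z^-=G(z^+)$ corresponds to a small closed
$1$-form supported in $B$. This form is $dA$ with $A$ supported in $B$.
Extend $A$ evenly and solve $A_f=A$.

Then the passage map on $B$ is $G$. For $z\notin\pm B$ we have
$\lambda=0$, so $c_z$ is a closed geodesic, and it coincides with $C_z$
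near $D$. This proves 1).

Let $L(z)$ be the value of $L$ on $C_z$. Near $D$ the function
$\tilde L=L\circ\pi_f$ equals $L$, except on directions corresponding
to $\pm B$, where both are less than $\ell/2$ in modulus. Use
$\tilde L$ on the spherical part and $\tilde L=L$ on the rest of the
bulb. Put $I_0=\exp(-1/(\tilde L^2-\ell^2))$ where $|\tilde L|>\ell$,
and $I_0=0$ on the rest of $SM$. This function has the properties
stated in 2).
\endpf

From now on $M$ carries the metric given by Propositions 6 and 7. Its
geodesic flow induces the limit system of Section 4.

\section{The first integral and the entropy of the geodesic flow on $M$}

\begin{proposition}
The geodesic flow on $M$ has a $C^\infty$ first integral $I$ on $SM$
with $dI\ne0$ on a dense open set. If the sphere in the bulb is large
enough, this set has normalized measure greater than $c_0$.
\end{proposition}

\pf
Near the disc $\Delta$ of step $k$ take the function equal to
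$\exp(1/K)$ in the interior of $\Delta$ and to zero elsewhere. It is
smooth and invariant under the return map, whose return time is
bounded. Extending it along the flow, by time reversal, and by zero, we
get a smooth first integral $I_k$. Its support is the $k$th island, and
$dI_k\ne0$ on a dense subset of this island. The supports of
$I_0,I_1,\dots$ are disjoint. Put $I=I_0+\sum\lambda_kI_k$, where
$\lambda_k>0$ decrease so fast that the series converges in $C^\infty$.

Vectors whose geodesics cross $\partial\Sigma$ are dense over the caps
and the cylinders. They are also dense over $\Sigma$. Indeed, rays from
one point diverge, so the argument with ends in Proposition 5 shows
that a whole interval of them cannot stay in $\Sigma$. Each such
geodesic has a noncritical site, and the islands are dense among sites.
Together with Proposition 7, this shows that $\{dI\ne0\}$ is dense.

Let the radius of the sphere tend to infinity, with the size of $D$
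fixed. The choice of $W$ does not depend on this radius, and the area
of the rest of $M$ stays bounded. The proportion of vectors over the
sphere with $|\tilde L|\le\ell$ tends to zero, provided $f$ is taken
small. This proves the second statement.
\endpf

The function $\exp(-1/|p|^2)\,I(x,p/|p|)$ is smooth on all of $T^*M$
and commutes with the Hamiltonian. So the flow is Liouville integrable.

\begin{proposition}
The Liouville entropy of the geodesic flow on $M$ is positive.
\end{proposition}

\pf
The set $\Omega$ of noncritical sites outside all tubes has positive
area. The area is a constant multiple of the flux of the Liouville
measure, which is finite. So almost every orbit starting in $\Omega$
returns there infinitely often, and the return time is integrable. By
Birkhoff's theorem, the $n$th return occurs at a time $O(n)$.

The changes made at different steps have disjoint supports. Hence a
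finite piece of an orbit, together with its variations, is the same as
in $\Sy_k$ for large $k$. The sites in $\Omega$ are free, and their
orbits avoid the islands. By Proposition 4, the Dirichlet variation
satisfies $|\eta|\ge c\cdot1.2^n$ at the $n$th return.

The geodesics with $|L|\le\ell$ cross the parallels $V=V_0/4$ in
$\Sigma$ uniformly transversally. So $|\eta|$ is at most a constant
times the norm of the corresponding tangent vector to $SM$ at the
crossing. Therefore the flow has a positive Lyapunov exponent on a set
of positive Liouville measure. By Pesin's formula \cite{Pe}, the
entropy of a smooth volume-preserving flow on a closed manifold is the
integral of the sum of its positive exponents.
\endpf

\begin{corollary}
The geodesic flow on $M$ has positive topological entropy.
\end{corollary}

This follows from Proposition 9 and the variational principle.

\begin{corollary}
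In every dimension $n\ge2$ there are closed manifolds with arbitrarily
large first Betti number which carry $C^\infty$ integrable geodesic
flows of positive Liouville entropy. For $n\ne3$ there are also simply
connected manifolds carrying such flows.
\end{corollary}

For the proof take $M\times T^{n-2}$ with $M$ of large genus, the
sphere $S^2$, and $S^2\times S^{n-2}$ for $n\ge4$. The first factor has
the metric constructed above, and the second is flat or round. The
integrals of the factors together form a complete commuting family, and
the positive exponents of the first factor persist.

Statements i) and ii) of Theorem 1 are contained in Proposition 8,
statement iii) is Proposition 9, and statement iv) is Corollary 1.

\end{document}
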